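\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{problem*}{Problem}
\def\R{\mathbb R}
\def\Z{\mathbb Z}

\begin{document}

\title[On the Barker--Larman problem]{The Barker--Larman Problem on \\ Tangent Sections of Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Barker and Larman asked whether a convex body is determined by the volumes of its sections by the hyperplanes tangent to a sphere in its interior. We show that the answer is negative in $\R^4$, even when one of the two bodies is a ball and the other is origin-symmetric with real-analytic boundary.

We first compute the variations of the section function at a ball by Fourier series. For a dense set of radii, the first variation vanishes on an arithmetic progression of modes, and the second variation has an explicit non-spherical zero. We then correct this infinitesimal solution to an exact one by a Newton iteration with small divisors. Finally, we show that the radii of the balls which are not determined by their tangent sections fill a set of positive measure in every interval.
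\end{abstract}

\section{Do the sections tangent to a sphere determine a convex body?}

An origin-symmetric convex body is determined by the volumes of its sections by hyperplanes through the origin. This classical fact is one of the starting points of geometric tomography \cite{G}. It fails without symmetry, because a hyperplane through the origin cannot tell a body from its reflection. A natural remedy is to move all the hyperplanes a fixed distance away from the origin.

\subsection{The Barker--Larman problem}

Let $B$ be the closed unit ball of $\R^n$, and let $K$ be a convex body containing $B$ in its interior. The \emph{tangent sections} of $K$ have volumes
\[ A_K(\nu)=\operatorname{vol}_{n-1}\bigl(K\cap\{x: x\cdot\nu=1\}\bigr),\qquad \nu\in S^{n-1}. \]
In 2001, Barker and Larman \cite{BL} posed the following question.

\begin{problem*}
If $A_K=A_L$, must $K=L$? In particular, if $A_K$ is constant, must $K$ be a ball?
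\end{problem*}

The known uniqueness results include the following.
\begin{enumerate}
\item In the plane, a body whose tangent chords have constant length is a disk \cite{BL}. The question for constant chords goes back to Santal\'o \cite{S}.
\item The answer is positive if hyperplanes are replaced by tangent subspaces of codimension at least two \cite{BL}.
\item The answer is positive if $K$ and $L$ are polytopes \cite{Y}.
\item A symmetric body of revolution in $\R^4$ with $A_K\equiv A$ is a ball, provided that $A$ satisfies an arithmetic condition. This is due to Haddad and Ryabogin \cite{HR}, who also showed that such values $A$ form a set of positive Hausdorff dimension.
\end{enumerate}
In the other direction, Haddad \cite{H} recently constructed an approximate counterexample in $\R^4$. That paper and \cite{HR} are the closest earlier work. To our knowledge, no exact counterexample was known in any dimension.

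\subsection{Our results}

We answer both questions in the negative.

\begin{theorem}\label{main}
There is a convex body $K\subset\R^4$ which contains $B$ in its interior, is not a ball, and has $A_K$ constant. It can be taken to be an origin-symmetric body of revolution with real-analytic boundary.
\end{theorem}

To describe the examples, we call $\beta:\R\to(0,\pi/2)$ a \emph{profile} if it is real-analytic, even and $\pi$-periodic, and $|\beta'|<1$. Let $K_\beta\subset \R^4$ be the star body whose radial function equals $\sec\beta(m)$ in the directions making angle $m$ with the first coordinate axis. This body is origin-symmetric and contains $B$ in its interior. Its boundary is real-analytic, because $\beta$ is an analytic function of $\cos m$. It is convex if $\cos\beta+(\cos\beta)''>0$, and it is a ball only if $\beta$ is constant.

Throughout the paper we fix
\[ \theta_0=\frac{p\pi}{q},\qquad q \text{ odd},\quad \gcd(p,q)=1,\quad 0<2p<q. \]
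We call $\eta>0$ \emph{admissible} if
\begin{equation}\label{dioph}
|\sin k(\theta_0+\eta)|\ge \eta\,k^{-2}\qquad\text{for all integers }k\ge1.
\end{equation}
Most small $\eta$ are admissible (Lemma \ref{adm}), so Theorem \ref{main} is a consequence of the next result.

\begin{theorem}\label{exist}
For every sufficiently small admissible $\eta$ there is a profile
\[ \beta(m)=\theta_0+\eta\Bigl(2\,\frac{\sin qm}{\sin m}-1\Bigr)+O(\eta^2), \]
with the error measured in $C^2$, such that $K_\beta$ is convex and $A_{K_\beta}$ is constant.
\end{theorem}

The simplest case is $\theta_0=\pi/3$. Here $\beta=\pi/3+\eta(1+4\cos 2m)+O(\eta^2)$, and the bodies are close to the ball of radius $2$.

Call $R>1$ \emph{exceptional} if $A_K=A_{RB}$ for some convex body $K\neq RB$ in $\R^4$.

\begin{theorem}\label{measure}
Every open interval in $(1,\infty)$ contains a compact set of exceptional radii of positive Lebesgue measure.
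\end{theorem}

\subsection{A discussion of the proofs}

The first step is in the spirit of Khan's work on Hall's conjecture for random triangles \cite{K}. There, a geometric integral is expanded about the ball and the deformation is decomposed in a Fourier series. The first variation vanishes, so the Fourier coefficients of the second variation decide the local behavior. In that problem they have one sign, which makes the ball a local maximum. We apply a similar expansion to $A_K$ and reach the opposite kind of conclusion.

In Section 2 we show that, at the ball of radius $\sec\theta_0$, the first variation vanishes on the modes divisible by $q$. On these modes the second variation gives a quadratic equation, and this equation has a non-spherical solution. The solution extends to a profile whose tangent sections are constant up to high order. Approximate counterexamples in $\R^4$ are due to Haddad \cite{H}, and we do not claim their existence as new. We prove the version that we need, which covers every odd $q$.

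In Section 3 we pass to an exact solution, which is the main new step. Following consecutive tangent chords defines a map of the circle, a point of view also taken in \cite{HR}. We look for the body together with a conjugacy of this map to a rotation. We solve the resulting difference equation by Newton's method, using the factorization of the linearized operator from the Lagrangian approach to KAM theory \cite{SZ,LM}. The twist theorem itself does not apply, since the twist vanishes and changes sign on the axis of revolution. Symmetry allows us to divide by the twist anyway, and one scalar obstruction remains. We remove it by adjusting the volume of the sections. The relevant coefficient is found by differentiating a family of approximate solutions, much as a coefficient in \cite{K} is found by translating the disk.

In Section 4 we compare nearby solutions and prove Theorem \ref{measure}. Three elementary lemmas are proved in the appendix. No results from the papers cited above are used in the proofs.

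\section{The second variation has a non-spherical zero}

\subsection{Some definitions}

All constants, including those implicit in $O(\cdot)$, depend only on $p$ and $q$. We call $f$ \emph{antiperiodic} if $f(x+\pi)=-f(x)$. For a $2\pi$-periodic function $f$, let $\langle f\rangle$ be its mean, and let
\[ \Pi f(x)=\frac1q\sum_{j=0}^{q-1}f\Bigl(x+\frac{2\pi j}{q}\Bigr) \]
be its projection onto the frequencies divisible by $q$. Note that $\Pi(fz)=z\,\Pi f$ whenever $\Pi z=z$. For even $f$ we define the numbers $[f]_k$ by
\[ f(m)\sin m=\sum_{k\ge1}[f]_k\sin km. \]
Finally, we set
\[ \Phi(\alpha,s)=3\sin\alpha\tan^2s+2\cos\alpha\tan^3s,\qquad g(s)=\frac{\sin s}{\cos^4s}. \]
Direct differentiation gives
\begin{equation}\label{dPhi}
\partial_s\Phi(\alpha,s)=6g(s)\sin(\alpha+s).
\end{equation}

\subsection{The section function}

Let $\beta$ be a profile. Since $|\beta'|<1$, there are unique functions $\beta_\pm(\alpha)$ with
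\begin{equation}\label{bpm}
\beta_\pm(\alpha)=\beta\bigl(\alpha\pm\beta_\pm(\alpha)\bigr).
\end{equation}
They are $\pi$-periodic, and $\beta_-(\alpha)=\beta_+(-\alpha)$. Hence the function
\[ S_\beta(\alpha)=\Phi\bigl(\alpha,\beta_+(\alpha)\bigr)+\Phi\bigl(-\alpha,\beta_-(\alpha)\bigr) \]
is even and antiperiodic.

\begin{lemma}\label{section}
If $K_\beta$ is convex and $S_\beta(\alpha)=\mu\cos\alpha$ for a constant $\mu$, then $A_{K_\beta}\equiv\pi\mu/3$.
\end{lemma}

\begin{proof}
Write $K_\beta=\{(x,y)\in\R\times\R^3: |x|\le x_0,\ |y|^2\le P(x)\}$. By symmetry it suffices to consider the volume $A(\alpha)$ of the section with normal $(\cos\alpha,\sin\alpha,0,0)$. For $0<\alpha<\pi$ this hyperplane is $y_1=Y$, where $Y=(1-x\cos\alpha)/\sin\alpha$. Slicing the section into disks gives
\[ A(\alpha)\sin\alpha=\pi\int_{-x_0}^{x_0}(P-Y^2)_+\,dx. \]
Parametrize the line $y_1=Y$ by $x=\cos\alpha-t\sin\alpha$ and $Y=\sin\alpha+t\cos\alpha$. The point with $t=\tan s$ has polar angle $\alpha+s$ and distance $\sec s$ from the origin. By \eqref{bpm}, it lies in $K_\beta$ exactly when $-\beta_-\le s\le\beta_+$. At fixed $x$ we have $\partial_\alpha Y=-t/\sin\alpha$. Therefore
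\[ \bigl(A(\alpha)\sin\alpha\bigr)'=2\pi\int_{-\tan\beta_-}^{\tan\beta_+}t\,(\sin\alpha+t\cos\alpha)\,dt=\frac\pi3\,S_\beta(\alpha). \]
Since $A$ is continuous on $[0,\pi]$, integrating from $0$ proves the lemma.
\end{proof}

We now expand $S_\beta=\sum_{k\ge1}S_k\cos k\alpha$. The next formula is a form of the Funk--Hecke theorem.

\begin{lemma}[The Fourier coefficients of $S_\beta$]\label{fourier}
Let $G_k(t)=\int_0^t g(s)\sin ks\,ds$. Then $S_k=12\,[G_k\circ\beta]_k$.
\end{lemma}

\begin{proof}
The two terms of $S_\beta$ contribute equally to $S_k$. By \eqref{dPhi},
\[ S_k=\frac{12}{\pi}\int_0^{2\pi}\int_0^{\beta_+(\alpha)}g(s)\sin(\alpha+s)\cos k\alpha\,ds\,d\alpha. \]
Put $m=\alpha+s$. The condition $s\le\beta_+(\alpha)$ becomes $s\le\beta(m)$, so
\[ S_k=\frac{12}{\pi}\int_0^{2\pi}\int_0^{\beta(m)}g(s)\sin m\,(\cos km\cos ks+\sin km\sin ks)\,ds\,dm. \]
The first term is odd in $m$ and integrates to zero. The second gives the claim.
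\end{proof}

\subsection{Calculating the first and second variations}

By Lemma \ref{section}, we want $S_k=0$ for all $k\ge2$. Put $\beta=\theta_0+\epsilon b$ and expand $G_k$ about $\theta_0$. The constant term does not contribute when $k\ge2$. Since $G_k'(\theta_0)=g(\theta_0)\sin k\theta_0$ vanishes exactly when $q\mid k$, there are two cases. For $k\ge2$ we have
\begin{align}
S_k&=12\,\epsilon\,g(\theta_0)\sin(k\theta_0)\Bigl([b]_k+\sum_{i\ge2}c_{k,i}\,\epsilon^{i-1}[b^i]_k\Bigr) &&\text{if }q\nmid k,\label{first}\\
S_k&=6\,\epsilon^2k\,g(\theta_0)\cos(k\theta_0)\Bigl([b^2]_k+\sum_{i\ge3}c_{k,i}\,\epsilon^{i-2}[b^i]_k\Bigr) &&\text{if }q\mid k,\label{second}
\end{align}
where the $c_{k,i}$ are real numbers independent of $b$ and $\epsilon$.

The first variation therefore requires that $b\sin m$ contain only the frequency $1$ and frequencies divisible by $q$. The second variation requires that $\Pi(b^2\sin m)=0$. Constants satisfy both conditions, and they correspond to balls. There is also another solution.

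\begin{lemma}\label{bzero}
The function $b_0=2\sin qm/\sin m-1$ satisfies
\[ b_0\sin m=2\sin qm-\sin m,\qquad \Pi(b_0^2\sin m)=0,\qquad \Pi b_0=1. \]
\end{lemma}

\begin{proof}
Let $W=\sin qm/\sin m=1+2\cos2m+\dots+2\cos(q-1)m$. No nonzero frequency of $W$ is divisible by $q$, so $\Pi W=1$ and $\Pi b_0=1$. Also $b_0^2\sin m=4(W-1)\sin qm+\sin m$, whose projection is $4(\Pi W-1)\sin qm=0$.
\end{proof}

The identity $\Pi b_0=1$ makes this solution nondegenerate, so the higher variations give no further obstruction. In Lemmas \ref{higher} and \ref{approx}, the error terms are holomorphic in the angle and in the small parameter, and the bounds are uniform on any fixed horizontal strip.

\begin{lemma}\label{higher}
There are even $\pi$-periodic trigonometric polynomials $b_1,\dots,b_5$ and a real polynomial $\mu_*(\epsilon)$ such that $\beta_\epsilon=\theta_0+\sum_{j=0}^5\epsilon^{j+1}b_j$ satisfies
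\[ S_{\beta_\epsilon}(\alpha)=\mu_*(\epsilon)\cos\alpha+O(\epsilon^7). \]
Moreover $\mu_*(\epsilon)=\mu_0+\mu_1\epsilon+O(\epsilon^2)$, where $\mu_0=4\tan^3\theta_0$ and $\mu_1=-12\,g(\theta_0)\sin\theta_0\ne0$.
\end{lemma}

The proof is in the appendix.

\section{The approximate solutions can be made exact}

In this section we prove Theorem \ref{exist}, which we recall.

\begin{theorem*}
For every sufficiently small admissible $\eta$ there is a profile $\beta=\theta_0+\eta b_0+O(\eta^2)$ such that $K_\beta$ is convex and $A_{K_\beta}$ is constant.
\end{theorem*}

\subsection{The set-up}

Let $\theta=\theta_0+\eta$, and define
\[ Df(\varphi)=f(\varphi+\theta)-f(\varphi-\theta),\qquad Mf(\varphi)=\tfrac12\bigl(f(\varphi+\theta)+f(\varphi-\theta)\bigr). \]
Our unknowns are an odd $\pi$-periodic function $v$ and a real number $\mu$. Put
\[ u=\varphi+v,\qquad \hat m=\varphi+Mv,\qquad \hat\beta=\theta+\tfrac12Dv, \]
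so that $u(\varphi\pm\theta)=\hat m(\varphi)\pm\hat\beta(\varphi)$. Geometrically, the tangent lines to the unit circle at the angles $u(\varphi-\theta)$ and $u(\varphi+\theta)$ meet at the point with polar angle $\hat m$ and radius $\sec\hat\beta$. These points will trace out the meridian of the body. Define
\[ E(v,\mu)(\varphi)=\Phi\bigl(u(\varphi),\hat\beta(\varphi+\theta)\bigr)+\Phi\bigl(-u(\varphi),\hat\beta(\varphi-\theta)\bigr)-\mu\cos u(\varphi). \]
Since $u$ is odd and $\hat\beta$ is even, $E$ is even and antiperiodic.

Suppose that a profile $\beta$ satisfies $\hat\beta=\beta\circ\hat m$. Then
\begin{equation}\label{fixed}
\hat\beta(\varphi\pm\theta)=\beta\bigl(u(\varphi)\pm\hat\beta(\varphi\pm\theta)\bigr).
\end{equation}
Comparing with \eqref{bpm} gives $\hat\beta(\varphi\pm\theta)=\beta_\pm(u(\varphi))$, and so
\begin{equation}\label{ES}
E(v,\mu)=S_\beta\circ u-\mu\cos u.
\end{equation}
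Our goal is therefore to solve $E(v,\mu)=0$. Lemma \ref{higher} provides a starting point.

\begin{lemma}\label{approx}
There are polynomials $\bar v$ and $\bar\mu$ in $\eta$ with the following properties. The coefficients of $\bar v$ are odd $\pi$-periodic trigonometric polynomials, those of $\bar\mu$ are real, and
\[ E(\bar v,\bar\mu)=O(\eta^7),\qquad \bar v=O(\eta),\qquad \theta+\tfrac12D\bar v=\theta_0+\eta b_0+O(\eta^2). \]
Moreover $\bar\mu=\mu_0+\mu_1\eta+O(\eta^2)$.
\end{lemma}

\begin{lemma}\label{adm}
The set of $\eta\in(0,t)$ that are not admissible has measure $O(t^2)$ as $t\to0$.
\end{lemma}

Both lemmas are proved in the appendix. From now on, $\eta$ is small and admissible.

\subsection{The linearized equation}

Write $f^\pm(\varphi)=f(\varphi\pm2\theta)$. Then $E=\mathcal E(u^-,u,u^+,\mu)$, where
\[ \mathcal E(\alpha^-,\alpha,\alpha^+,\mu)=\Phi\Bigl(\alpha,\frac{\alpha^+-\alpha}2\Bigr)+\Phi\Bigl(-\alpha,\frac{\alpha-\alpha^-}2\Bigr)-\mu\cos\alpha. \]
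Let $H(\alpha,\alpha')=3g\bigl(\frac{\alpha'-\alpha}2\bigr)\sin\frac{\alpha+\alpha'}2$. By \eqref{dPhi},
\[ \partial_{\alpha^+}\mathcal E=H(\alpha,\alpha^+),\qquad \partial_{\alpha^-}\mathcal E=H(\alpha^-,\alpha). \]
If $(v,\mu,\theta)$ is varied in the direction $(\xi,\lambda,\Delta)$, then the first-order change of $E$ is
\[ dE=\xi\,\partial_\alpha\mathcal E+H(u,u^+)(\xi+2\Delta u')^++H(u^-,u)(\xi-2\Delta u')^--\lambda\cos u. \]
Define the \emph{twist}
\[ a(\varphi)=3g(\hat\beta(\varphi))\,\sin\hat m(\varphi)\;u'(\varphi-\theta)\,u'(\varphi+\theta). \]
It is odd and antiperiodic.

\begin{lemma}\label{linear}
If $\xi=u'w$, then
\begin{equation}\label{lin}
u'\,dE=u'wE'+D\bigl(a\,(Dw+2\Delta)\bigr)-\lambda\,u'\cos u,
\end{equation}
where the primes denote derivatives in $\varphi$.
\end{lemma}

\begin{proof}
The chain rule gives $E'=u'\,\partial_\alpha\mathcal E+H(u,u^+)(u')^++H(u^-,u)(u')^-$. Hence
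\[ dE-wE'=H(u,u^+)(u')^+(w^+-w+2\Delta)-H(u^-,u)(u')^-(w-w^-+2\Delta)-\lambda\cos u. \]
Multiply by $u'$, and note that $a(\varphi+\theta)=H(u,u^+)\,u'\,(u')^+$ and $a(\varphi-\theta)=H(u^-,u)\,(u')^-u'$.
\end{proof}

\subsection{Inverting the two factors}

We work with $2\pi$-periodic functions that are real on $\R$ and holomorphic for $|\operatorname{Im}\varphi|<\rho$, where $\frac14\le\rho\le1$. Let $\|\cdot\|_\rho$ be the supremum norm on this strip.

Since $D\sin k\varphi=2\sin k\theta\cos k\varphi$, an even function $f$ of mean zero has a unique odd preimage $D^{-1}f$. The $k$th cosine coefficient of $f$ is at most $2e^{-k\rho}\|f\|_\rho$ in absolute value, so \eqref{dioph} gives
\begin{equation}\label{Dinv}
\|D^{-1}f\|_{\rho-\delta}\le\eta^{-1}\|f\|_\rho\sum_{k\ge1}k^2e^{-k\delta}\le C\eta^{-1}\delta^{-3}\|f\|_\rho.
\end{equation}
The operator $D^{-1}$ preserves $\pi$-periodicity and antiperiodicity.

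Next, an odd $2\pi$-periodic function $f$ vanishes on $\pi\Z$, so $f/\sin\varphi$ is holomorphic. We have $|\sin\varphi|\ge\sinh|\operatorname{Im}\varphi|$, and so the maximum principle gives
\begin{equation}\label{div}
\|f/\sin\varphi\|_\rho\le4\|f\|_\rho.
\end{equation}

Let $U_\rho$ be the set of odd $\pi$-periodic $v$ with $\|v'\|_\rho\le\kappa$, where $\kappa>0$ is a small constant. Such $v$ satisfy $\|v\|_\rho\le C\kappa$. For $v\in U_\rho$ and $\eta\le\kappa$, the function $a-3g(\theta_0)\sin\varphi$ is odd and has norm $O(\kappa)$. By \eqref{div},
\[ a/\sin\varphi=3g(\theta_0)+O(\kappa). \]
We fix $\kappa$ so small that on the strip $|a/\sin\varphi|\ge g(\theta_0)$, $\frac12\le|u'|\le2$, and $\hat\beta$ stays in a small disk about $\theta_0$. Then the derivatives of $\mathcal E$ of order at most two are uniformly bounded at the relevant points, as long as $|\mu-\mu_0|\le1$.

For an even antiperiodic function $f$, which automatically has mean zero, put
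\[ Jf=\frac{D^{-1}f}{a}. \]
The numerator is odd, so it vanishes at the zeros of $a$. Thus $Jf$ is holomorphic, even and $\pi$-periodic. By \eqref{Dinv} and \eqref{div}, if $\rho-\delta\ge\frac14$ then
\begin{equation}\label{J}
\|Jf\|_{\rho-\delta}\le C\eta^{-1}\delta^{-3}\|f\|_\rho.
\end{equation}
Also $J(D(af))=f$ for every even $\pi$-periodic $f$.

\subsection{The scalar obstruction}

Before we can apply $D^{-1}$ a second time, we must remove a mean. This is possible when the number
\[ T(v)=\bigl\langle J(u'\cos u)\bigr\rangle \]
is nonzero. By \eqref{div}, the function $a/\sin\varphi$ is a Lipschitz function of $v'$. Together with \eqref{Dinv}, this gives
\begin{equation}\label{Tlip}
|T(v)-T(\tilde v)|\le C\eta^{-1}\|v'-\tilde v'\|_{1/2}\qquad\text{for }v,\tilde v\in U_{1/2}.
\end{equation}
We can evaluate $T(\bar v)$ without computing any Fourier series.

\begin{lemma}\label{twist}
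We have $T(\bar v)=T_0+O(\eta)$, where $T_0=2/\mu_1\ne0$.
\end{lemma}

\begin{proof}
Apply \eqref{lin} at $(\bar v,\bar\mu)$ with $\xi=\partial_\eta\bar v$, $\lambda=\partial_\eta\bar\mu$ and $\Delta=1$. Then $dE$ is the total $\eta$-derivative of $E(\bar v,\bar\mu)$. By Lemma \ref{approx} and Cauchy's estimates, $dE=O(\eta^6)$ and $E'=O(\eta^7)$. Hence
\[ D\bigl(a\,(Dw+2)\bigr)-\lambda\,u'\cos u=O(\eta^6). \]
Apply $J$ and take the mean. Since $\langle Dw\rangle=0$, we obtain $2-\lambda T(\bar v)=O(\eta^5)$. Finally, $\lambda=\mu_1+O(\eta)$.
\end{proof}

\subsection{The Newton step}

\begin{lemma}\label{newton}
Let $\frac12\le\rho-3\delta<\rho\le1$. Suppose that $v\in U_\rho$, $|\mu-\mu_0|\le1$ and $|T(v)|\ge|T_0|/2$, and put $e=\|E(v,\mu)\|_\rho$. Then there are an odd $\pi$-periodic function $\xi$ and a real number $\lambda$ with
\begin{equation}\label{step}
\|\xi'\|_{\rho-3\delta}+|\lambda|\le C\eta^{-3}\delta^{-10}e
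\end{equation}
and the following property. If $v+\xi\in U_{\rho-3\delta}$ and $|\mu+\lambda-\mu_0|\le1$, then
\begin{equation}\label{quad}
\|E(v+\xi,\mu+\lambda)\|_{\rho-3\delta}\le C\eta^{-6}\delta^{-20}e^2.
\end{equation}
\end{lemma}

\begin{proof}
Set
\[ \lambda=\frac{\langle J(u'E)\rangle}{T(v)},\qquad w=D^{-1}\bigl(\lambda J(u'\cos u)-J(u'E)\bigr),\qquad \xi=u'w. \]
The choice of $\lambda$ makes the argument of $D^{-1}$ have mean zero. The functions $w$ and $\xi$ are odd and $\pi$-periodic. From \eqref{J} and \eqref{Dinv} we obtain, in turn,
\[ |\lambda|\le C\eta^{-1}\delta^{-3}e,\qquad \|Dw\|_{\rho-\delta}\le C\eta^{-2}\delta^{-6}e,\qquad \|w\|_{\rho-2\delta}\le C\eta^{-3}\delta^{-9}e. \]
Cauchy's estimate now gives \eqref{step}.

By construction, $D(aDw)-\lambda u'\cos u=-u'E$. Thus \eqref{lin} with $\Delta=0$ gives $E+dE=wE'$, whose norm on the smallest strip is at most $C\eta^{-3}\delta^{-10}e^2$. By Taylor's theorem for $\mathcal E$, the function $E(v+\xi,\mu+\lambda)$ differs from $E+dE$ by at most $C(\|\xi\|_{\rho-3\delta}+|\lambda|)^2$. This proves \eqref{quad}.
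\end{proof}

\subsection{Finishing the proof}

Start from $(\bar v,\bar\mu)$ and apply Lemma \ref{newton} repeatedly, with
\[ \rho_0=1,\qquad \delta_n=2^{-n}/12,\qquad \rho_{n+1}=\rho_n-3\delta_n. \]
The widths $\rho_n$ decrease to $\frac12$. Let $e_n$ be the error after $n$ steps, and put $x_n=\eta^{-6}e_n$. Lemma \ref{approx} gives $x_0\le C\eta$. We claim that, for small $\eta$, every step is defined and
\[ x_n\le2^{-20n}x_0. \]

Suppose that this bound holds up to the index $n$. By \eqref{step}, the correction made at each index $j\le n$ has size at most $C\eta^32^{10j}x_j\le C\eta^42^{-10j}$. The corrections so far therefore total $O(\eta^4)$, uniformly in $n$. By \eqref{Tlip} and Lemma \ref{twist}, the new iterate has $T=T_0+O(\eta)$. So for small $\eta$ it satisfies all the hypotheses of Lemma \ref{newton}. Then \eqref{quad} gives
\[ x_{n+1}\le C_12^{20n}x_n^2\le C_1x_0\cdot2^{-20n}x_0, \]
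with $C_1$ independent of $n$ and $\eta$. This is at most $2^{-20(n+1)}x_0$ once $C_1x_0\le2^{-20}$, and the claim follows.

The iterates converge to a pair $(v_\eta,\mu_\eta)$ with
\begin{equation}\label{exact}
E(v_\eta,\mu_\eta)=0,\qquad \|v_\eta'-\bar v'\|_{1/2}+|\mu_\eta-\bar\mu|\le C\eta^4,\qquad T(v_\eta)=T_0+O(\eta).
\end{equation}
For this solution, $\hat m=\varphi+O(\eta)$ and $\hat\beta=\theta_0+\eta b_0+O(\eta^2)$ on the strip of width $\frac12$. These estimates therefore hold on $\R$ together with any fixed number of derivatives. In particular, $\hat m$ is an odd analytic diffeomorphism of $\R$ which commutes with translation by $\pi$.

Define $\beta=\hat\beta\circ\hat m^{-1}$. This is a profile, and $\beta=\theta_0+\eta b_0+O(\eta^2)$ in $C^2$. Since $\cos\beta+(\cos\beta)''=\cos\theta_0+O(\eta)>0$, the body $K_\beta$ is convex. The map $u$ is onto $\R$, so \eqref{ES} gives $S_\beta(\alpha)=\mu_\eta\cos\alpha$ for all $\alpha$. By Lemma \ref{section}, $A_{K_\beta}\equiv\pi\mu_\eta/3$. This proves Theorem \ref{exist}.

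Since $b_0$ is not constant, $K_\beta$ is not a ball when $\eta$ is small. Together with Lemma \ref{adm}, this proves Theorem \ref{main}. \qed

\section{The exceptional radii have positive measure}

We now prove Theorem \ref{measure}.

\begin{theorem*}
Every open interval in $(1,\infty)$ contains a compact set of exceptional radii of positive Lebesgue measure.
\end{theorem*}

The tangent sections of $RB$ have volume $\frac43\pi(R^2-1)^{3/2}$. So the number $R_\eta>1$ defined by $4(R_\eta^2-1)^{3/2}=\mu_\eta$ is exceptional, and $R_\eta\to\sec\theta_0$ as $\eta\to0$. We need to control how $\mu_\eta$ depends on $\eta$.

\begin{lemma}\label{bilip}
If $\eta$ and $\tilde\eta$ are small and admissible, and $|\tilde\eta-\eta|\le\eta^4$, then
\[ \mu_{\tilde\eta}-\mu_\eta=\bigl(\mu_1+O(\eta)\bigr)(\tilde\eta-\eta). \]
\end{lemma}

\begin{proof}
Put $\Delta=\tilde\eta-\eta$, $\lambda=\mu_{\tilde\eta}-\mu_\eta$ and $\xi=v_{\tilde\eta}-v_\eta$. The symbols $u,a,D,J,T$ will refer to the solution with parameter $\eta$. Let
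\[ d_\rho=\|\xi\|_\rho+|\lambda|+|\Delta|,\qquad d=d_{1/4}. \]
By \eqref{exact}, $d_{1/2}\le C\eta^4$. The three-lines theorem and the Cauchy--Schwarz inequality give
\[ d_{3/8}^2\le d_{1/4}\,d_{1/2}\le C\eta^4d. \]

Write $\tilde u=\varphi+v_{\tilde\eta}$ and $\tilde\theta=\theta_0+\tilde\eta$. On the strip of width $11/32$, Taylor's theorem and Cauchy's estimates give
\[ \tilde u(\varphi\pm2\tilde\theta)-u(\varphi\pm2\theta)=(\xi\pm2\Delta u')^\pm+O(d_{3/8}^2). \]
Both solutions make $\mathcal E$ vanish. Expanding $\mathcal E$ about the first one, we find that $dE=O(d_{3/8}^2)$. With $w=\xi/u'$, the identity \eqref{lin} becomes
\[ D\bigl(a\,(Dw+2\Delta)\bigr)-\lambda\,u'\cos u=Q,\qquad \|Q\|_{11/32}\le C\eta^4d. \]
The left side shows that $Q$ is even and antiperiodic. Applying $J$, we obtain
\begin{equation}\label{diff}
Dw+2\Delta=\lambda J(u'\cos u)+JQ,\qquad \|JQ\|_{5/16}\le C\eta^3d.
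\end{equation}
Taking the mean gives
\begin{equation}\label{mean}
|2\Delta-\lambda T|\le C\eta^3d,
\end{equation}
and so $|\lambda|\le C|\Delta|+C\eta^3d$. Now \eqref{diff} and \eqref{J} show that $\|Dw\|_{5/16}\le C\eta^{-1}|\Delta|+C\eta^2d$. Since $w$ is odd, \eqref{Dinv} gives $\|w\|_{1/4}\le C\eta^{-2}|\Delta|+C\eta d$. Altogether,
\[ d\le C\eta^{-2}|\Delta|+C\eta\,d, \]
so $d\le C\eta^{-2}|\Delta|$ for small $\eta$. Substituting this into \eqref{mean} gives $\lambda T=(2+O(\eta))\Delta$. The lemma follows because $T=2/\mu_1+O(\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{measure}]
The angles $p\pi/q$ with $q$ odd are dense in $(0,\pi/2)$. We can therefore choose $\theta_0$ so that $\sec\theta_0$ lies in the given interval. Take $t$ small. The admissible $\eta\in[t/2,t]$ form a compact set, which has positive measure by Lemma \ref{adm}. Its intersection $F$ with some closed interval of length at most $(t/2)^4$ also has positive measure. By Lemma \ref{bilip}, the map $\eta\mapsto R_\eta$ is bi-Lipschitz on $F$. Its image is a compact set of exceptional radii of positive measure, and it lies in the given interval when $t$ is small.
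\end{proof}

\section{The problem in other dimensions}

Our results concern $\R^4$ only, and they do not decide the problem in any other dimension. In $\R^n$, the first variation at the ball of radius $\sec\theta$ acts on the spherical harmonics of degree $l$ by a multiple of a Gegenbauer polynomial evaluated at $\cos\theta$. For every $n\ge3$ these multipliers vanish at some radii, so one can look for examples in the same way.

What is special about $n=4$ is that the multiplier is proportional to $\sin((l+1)\theta)$. Equivalently, the derivative in the proof of Lemma \ref{section} depends only on the endpoints of a chord. This is what leads to the exact factorization \eqref{lin}. For other $n\ge3$ there are additional nonlocal terms, and a substitute for Lemma \ref{newton} would be needed. In the plane, constant chords force a disk, but our method says nothing about two general bodies.

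\appendix

\section{The higher variations (Lemma \ref{higher})}

Put $b=\sum_{j=0}^5\epsilon^jb_j$. We choose the $b_j$ so that the expressions in parentheses in \eqref{first} and \eqref{second} are $O(\epsilon^6)$ for every $k\ge2$. Their constant terms vanish by Lemma \ref{bzero}.

Suppose that $b_0,\dots,b_{j-1}$ have been chosen. The coefficients of $\epsilon^j$ vanish exactly when
\[ [b_j]_k=r_k\quad(k\ge2,\ q\nmid k),\qquad\qquad [b_0b_j]_k=r_k\quad(q\mid k), \]
where the real numbers $r_k$ depend only on $b_0,\dots,b_{j-1}$. These functions are even $\pi$-periodic trigonometric polynomials. Hence $r_k=0$ for even $k$ and for all large $k$. Define
\[ y=\sum_{k\ge2,\ q\nmid k}r_k\sin km,\qquad z=\sum_{q\mid k}r_k\sin km-\Pi(b_0y),\qquad b_j=\frac{y+z}{\sin m}. \]
Both $y$ and $z$ are sine polynomials with odd frequencies, so $b_j$ is an even $\pi$-periodic trigonometric polynomial. The first set of conditions holds because $\Pi z=z$. Since $\Pi b_0=1$,
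\[ \Pi(b_0b_j\sin m)=\Pi(b_0y)+z=\sum_{q\mid k}r_k\sin km, \]
which is the second set. This completes the induction.

On any fixed strip, and for small complex $\epsilon$, the equations \eqref{bpm} for $\beta_\epsilon$ are solved by a contraction. So $S_{\beta_\epsilon}(\alpha)$ is jointly holomorphic in $\alpha$ and $\epsilon$. We have shown that $S_k=O(\epsilon^7)$ for each $k\ge2$. Therefore the Taylor coefficients of $S_{\beta_\epsilon}$ in $\epsilon$, up to order six, are multiples of $\cos\alpha$. Let $\mu_*$ be the Taylor polynomial of $S_1$ of degree six. By Lemma \ref{fourier},
\[ S_1=12\,G_1(\theta_0)+12\,\epsilon\,G_1'(\theta_0)[b_0]_1+O(\epsilon^2). \]
Since $G_1(t)=\frac13\tan^3t$ and $[b_0]_1=-1$, this gives the stated values of $\mu_0$ and $\mu_1$. \qed

\section{The approximate conjugacy (Lemma \ref{approx})}

We look for $\bar v=\sum_{j=1}^6\eta^jv_j$ and $\epsilon=\eta+\sum_{j=2}^6c_j\eta^j$ such that
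\begin{equation}\label{conj}
\theta+\tfrac12D\bar v=\beta_\epsilon(\varphi+M\bar v)+O(\eta^7).
\end{equation}
Let $D_0$ and $M_0$ be the operators $D$ and $M$ at $\eta=0$. Then $Df=D_0f+2\eta M_0f'+O(\eta^2)$. On odd $\pi$-periodic trigonometric polynomials, $D_0$ has the following properties.
\begin{enumerate}
\item Its range consists of the even $\pi$-periodic trigonometric polynomials $f$ with $\Pi f=0$.
\item Its kernel consists of those $z$ with $\Pi z=z$. The frequencies of such a $z$ are multiples of $2q$, so $M_0z=z$.
\end{enumerate}

At order $\eta$, equation \eqref{conj} reads $\frac12D_0v_1=b_0-1$. This is solvable because $\Pi b_0=1$. At order $\eta^{j+1}$, for $1\le j\le5$, it reads
\begin{equation}\label{order}
\tfrac12D_0v_{j+1}=b_0'\,M_0v_j-M_0v_j'+c_{j+1}b_0+R_j.
\end{equation}
Here $R_j$ is an even $\pi$-periodic trigonometric polynomial which depends only on $v_1,\dots,v_{j-1}$ and $c_2,\dots,c_j$.

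We can add any $z\in\ker D_0$ to $v_j$ without affecting the equations of lower order. Since $\Pi(b_0'z)=z\,(\Pi b_0)'=0$, doing so changes the projection of the right side of \eqref{order} by $-z'$. The term $c_{j+1}b_0$ contributes the constant $c_{j+1}$ to this projection. We choose $c_{j+1}$ to cancel the mean of the projection, and $z$ to cancel the rest. Then \eqref{order} can be solved for $v_{j+1}$. This proves \eqref{conj}.

By \eqref{conj}, equation \eqref{fixed} holds for $\beta_\epsilon$ up to an error $O(\eta^7)$. The maps $s\mapsto\beta_\epsilon(u\pm s)$ have Lipschitz constant $O(\eta)$, so $\hat\beta(\varphi\pm\theta)=(\beta_\epsilon)_\pm(u(\varphi))+O(\eta^7)$. With $\bar\mu=\mu_*(\epsilon)$, Lemma \ref{higher} gives
\[ E(\bar v,\bar\mu)=S_{\beta_\epsilon}\circ u-\mu_*(\epsilon)\cos u+O(\eta^7)=O(\eta^7). \]
The remaining assertions follow from $\epsilon=\eta+O(\eta^2)$. \qed

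\section{The admissible parameters (Lemma \ref{adm})}

Let $0<\eta<t$, where $t$ is small. First suppose that $k\le\pi/(2qt)$, so that $k\eta\le\pi/(2q)$. If $q\nmid k$, then $k\theta_0$ is at distance at least $\pi/q$ from $\pi\Z$, and so
\[ |\sin k(\theta_0+\eta)|\ge\sin\frac{\pi}{2q}\ge\eta. \]
If $q\mid k$, then $|\sin k(\theta_0+\eta)|=\sin k\eta\ge2k\eta/\pi\ge\eta$. So \eqref{dioph} holds for these $k$.

For each larger $k$, the set of $\theta\in[0,\pi]$ with $|\sin k\theta|<tk^{-2}$ has measure at most $\pi tk^{-2}$. Summing over $k>\pi/(2qt)$ gives $O(t^2)$. \qed

\end{document}
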